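\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}{Question}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{Spectral extremal and Ramsey results on large degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\flushleft\large\bf Abstract}
Write ${\rm ex}(n,H)$ and ${\rm spex}(n,H)$ for the largest size and the largest spectral radius among $H$-free graphs of order $n$. The standard approach to these values goes through the stability lemma of Nikiforov, and it needs $n$ to be exponential in the order $|H|$ of $H$. We show that the exponent depends on the degeneracy of $H$ and not on its order. Let $H$ be $d$-degenerate with chromatic number $r+1\ge3$. We prove that
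${\rm spex}(n,H)\le(1-\frac1r)n+n(|H|/n)^{c_r/d}$ for every $n$.
If $H$ is color-critical, we prove that the Tur\'an graph is the only edge extremal and the only spectral extremal graph once $n\ge2^{C_rd}|H|$. Both results are optimal up to the constants $c_r$ and $C_r$. In answer to a question of Zhai and Lin, the threshold in the spectral color-critical theorem is therefore linear for all graphs of bounded degeneracy. The proofs rest on an embedding theorem which also shows that every $d$-degenerate graph $H$ has Ramsey number at most $2^{O(d\chi(H))}|H|\le2^{O(d^2)}|H|$. This lowers the constant in Lee's solution of the Burr--Erd\H{o}s conjecture from doubly exponential to singly exponential.

\section{Introduction}

\subsection{Prerequisite}

For a graph $H$, let ${\rm EX}(n,H)$ and ${\rm SPEX}(n,H)$ consist of the $H$-free graphs of order $n$ that maximize the size and the spectral radius, respectively. The two maxima are ${\rm ex}(n,H)$ and ${\rm spex}(n,H)$. Much is now known about these families when $H$ is fixed and $n$ is large. Wang, Kang and Xue \cite{WKX} showed that ${\rm SPEX}(n,H)\subseteq{\rm EX}(n,H)$ if ${\rm ex}(n,H)$ exceeds the size of the Tur\'an graph $T_r(n)$ by a bounded amount. Fang and Lin \cite{FL}, building on Yuan \cite{Yuan}, obtained this inclusion for many edge blow-ups. Further general criteria appear in \cite{Byrne,FGKLZ}.

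These results rely on spectral stability \cite{Nstab,DKL}: a graph whose spectral radius is about that of $T_r(n)$ either resembles $T_r(n)$ or contains a complete $(r+1)$-partite graph with classes of size $\Omega(\log n)$. One finds $H$ inside that multipartite graph, so the method reaches only forbidden graphs of logarithmic order.

The restriction is already present in the basic exact theorem of the subject. A graph $H$ is \emph{color-critical} if $\chi(H-e)<\chi(H)$ for some edge $e$. For such $H$ with $\chi(H)=r+1\ge3$, theorems of Simonovits \cite{Sim} and Nikiforov \cite{Nsat} give
\begin{equation}\label{eq:exact}
{\rm SPEX}(n,H)={\rm EX}(n,H)=\{T_r(n)\}
\end{equation}
for large $n$. Let $n_0(H)$ be the least positive integer such that \eqref{eq:exact} holds for all $n\ge n_0(H)$. Nikiforov's bound on $n_0(H)$ is exponential in $|H|$. Linear bounds were known for complete graphs and odd cycles. Zhai and Lin \cite{ZL} added books and theta graphs, and asked the following.

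\begin{ques}[\cite{ZL}]\label{ques}
For which color-critical graphs $H$ is $n_0(H)$ linear in $|H|$?
\end{ques}

A graph is \emph{$d$-degenerate} if each of its subgraphs has a vertex of degree at most $d$, and its \emph{degeneracy} is the least such $d$. Our first result shows that this parameter governs $n_0(H)$.

\begin{thm}\label{thm:exact}
For every $r\ge2$ there is a constant $C$ with the following property. If $H$ is a $d$-degenerate color-critical graph with $\chi(H)=r+1$ and $n\ge2^{Cd}|H|$, then
$${\rm SPEX}(n,H)={\rm EX}(n,H)=\{T_r(n)\}.$$
\end{thm}

For arbitrary $H$ we obtain a spectral Erd\H{o}s--Stone--Simonovits theorem with no hypothesis relating $n$ and $H$.

\begin{thm}\label{thm:ess}
For every $r\ge2$ there is a constant $c>0$ such that, for every $n$ and every $d$-degenerate graph $H$ with $\chi(H)=r+1$,
$$\frac{2\,{\rm ex}(n,H)}{n}\le{\rm spex}(n,H)\le\Big(1-\frac1r\Big)n+n\Big(\frac{|H|}{n}\Big)^{c/d}.$$
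\end{thm}

For complete multipartite $H$ this gives, up to a constant depending on $r$, the sharp forms of the Erd\H{o}s--Stone theorem due to Bollob\'as, Erd\H{o}s and Simonovits \cite{BES} and to Chv\'atal and Szemer\'edi \cite{CS}. At the other extreme it applies to graphs $H$ of order linear in $n$. Bounds of this shape for bipartite $H$ are due to Alon, Krivelevich and Sudakov \cite{AKS} and to Lee \cite{Lee}.

Embedding large degenerate graphs is also the central difficulty in the Burr--Erd\H{o}s conjecture \cite{BuE}, which asserts that $d$-degenerate graphs have Ramsey number $R(H)=O_d(|H|)$. After work of Kostochka and Sudakov \cite{KS} and of Fox and Sudakov \cite{FS2}, among others, Lee \cite{Lee} proved the conjecture. He showed that $R(H)\le2^{d2^{O(r)}}|H|$ for all sufficiently large $d$-degenerate graphs $H$ of chromatic number $r$. As $r$ may be as large as $d+1$, the constant is doubly exponential in $d$, whereas Conlon, Fox and Sudakov \cite{CFS} conjecture the bound $2^{O(d)}|H|$. Our method removes one exponential.

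\begin{thm}\label{thm:ramsey}
Let $q,r\ge2$, $d,k\ge1$ and $n\ge q^{500qrd}k$. In every coloring of the edges of $K_n$ with $q$ colors, some color class contains all $d$-degenerate $r$-colorable graphs of order $k$. In particular, every $d$-degenerate graph $H$ satisfies
$$R(H)\le2^{1000d\chi(H)}|H|\le2^{1000d(d+1)}|H|.$$
\end{thm}

To our knowledge, a bound of this form was previously available only with the maximum degree in place of the degeneracy \cite{FS1}.

\subsection{Definitions and Notations}

We write $|G|$, $e(G)$, $\delta(G)$ and $\rho(G)$ for the order, size, minimum degree and spectral radius of $G$. For a set or tuple $Q$ of vertices, $N(Q)$ is the set of their common neighbors; it equals $V(G)$ if $Q$ is empty. We write $\deg(v,U)=|N(v)\cap U|$, and $K_r(t)$ for the complete $r$-partite graph with $t$ vertices in each class.

\begin{definition}
Let $G$ have order $n$ and let $U_1,\dots,U_r\subseteq V(G)$, not necessarily disjoint. A \emph{frame of width $t$} on $U_1,\dots,U_r$ is a sequence $T=(T_1,\dots,T_r)$ with $T_i\in U_i^t$, such that every entry of $T_i$ is adjacent to every entry of $T_j$ whenever $i\ne j$. Entries of $T_i$ may repeat. The number of such frames, divided by $n^{rt}$, is denoted by $z_t(U_1,\dots,U_r)$.
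\end{definition}

If all $U_i$ equal $V(G)$, we write $z_{r,t}(G)$. This is the homomorphism density of $K_r(t)$ in $G$. It lies in $[0,1]$, and it does not change when all vertices are replaced by independent sets of the same size.

\subsection{Main result and its applications}

Theorems \ref{thm:exact}--\ref{thm:ramsey} all come from the next result. It says that a graph with many copies of the small graph $K_r(16d)$ contains every $d$-degenerate $r$-colorable graph of small linear order.

\begin{thm}\label{thm:main}
Let $r\ge2$, $d\ge1$, $t=16d$ and $0<\alpha\le1$. Let $G$ be a graph of order $n$, and let $U_1,\dots,U_r\subseteq V(G)$ satisfy $z_t(U_1,\dots,U_r)>0$ and
\begin{equation}\label{eq:ratio}
z_t(U_1,\dots,U_r)\ge\alpha^t\,z_t(U_1,\dots,U_{i-1},U_{i+1},\dots,U_r)\qquad\text{for all } i\in[r].
\end{equation}
Let $H$ be a $d$-degenerate graph, properly colored with colors from $[r]$. If
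$$n\ge(100d)^{16}r^2\alpha^{-4}|H|,$$
then $H$ has an embedding into $G$ that maps the vertices of color $i$ into $U_i$ for every $i$.
\end{thm}

Note that \eqref{eq:ratio} holds whenever $z_t(U_1,\dots,U_r)\ge\alpha^t$.

The random greedy embedding in our proof is a streamlined version of Lee's \cite{Lee}. The notion of defect, the layers of $H$, the random splitting of the host and the ordering by defect all come from his paper. What is new is the preparation of the host graph. In \cite{KS,FS2,Lee}, dependent random choice is applied in about $r$ rounds, and the number of sampled vertices changes by a constant factor in each round. We sample a single uniformly random frame. A simultaneous form of dependent random choice was used by Fox, Sankar, Simkin, Zhou and Zhou \cite{FSSZZ} to extend Lee's theorem to hypergraphs.

The following proposition shows that Theorems \ref{thm:exact} and \ref{thm:ess} cannot be improved except for the constants.

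\begin{prop}\label{prop:sharp}
Let $r\ge2$.\\
(i) Let $H\ne K_{r+1}$ be color-critical with $\chi(H)=r+1$ and degeneracy $d$. Then $n_0(H)\ge|H|$, and $n_0(H)>\frac12e^{d/(4r)}$ if $d\ge4r\ln(8r)$.\\
(ii) For every $d\ge r$ there are arbitrarily large $d$-degenerate color-critical graphs $H$ with $\chi(H)=r+1$ and $n_0(H)\ge\frac14e^{d/(2r)}|H|$.\\
(iii) For every multiple $d$ of $r$, the exponent $c/d$ in Theorem \ref{thm:ess} cannot be replaced by a number larger than $r/d$.
\end{prop}

We next list some consequences.

{\bf Example 1.} Color-critical graphs.
Odd cycles, books, color-critical theta graphs and wheels with an odd rim are $3$-degenerate, and planar graphs are $5$-degenerate. Theorem \ref{thm:exact} gives a linear threshold for all color-critical graphs of these kinds. Together with Proposition \ref{prop:sharp} (i), it determines the threshold of every color-critical graph up to a power.

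\begin{cor}\label{cor:threshold}
If $H\ne K_{r+1}$ is color-critical with $\chi(H)=r+1\ge3$ and degeneracy $d$, then
$$\log n_0(H)=\Theta_r(d+\log|H|).$$
Thus, for fixed $r$, the threshold $n_0(H)$ is polynomial in $|H|$ if and only if $d=O(\log|H|)$. It is linear in $|H|$ whenever $d$ is bounded.
\end{cor}

{\bf Example 2.} Edge blow-ups.
For $p\ge2$, the graph $F^{p+1}$ arises from $F$ by extending every edge to a copy of $K_{p+1}$ with $p-1$ private new vertices. Let $F$ be $d$-degenerate with at least one edge. Then $F^{p+1}$ is $\max\{d,p\}$-degenerate, has at most $pd|F|$ vertices, and has chromatic number $\max\{\chi(F),p+1\}$. If $F$ is color-critical with $\chi(F)\ge p+2$, then $F^{p+1}$ is color-critical too. Theorems \ref{thm:exact} and \ref{thm:ess} now give results in which $F$ may have linear order.

\begin{cor}
Let $F$ be $d$-degenerate with at least one edge, let $p\ge2$, and put $r=\max\{\chi(F)-1,p\}$. There are constants $c,C>0$, depending only on $r$, such that
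$${\rm spex}(n,F^{p+1})\le\Big(1-\frac1r\Big)n+2n\Big(\frac{|F|}{n}\Big)^{c/d}\qquad\text{for all } n.$$
If $F$ is color-critical, $\chi(F)\ge p+2$ and $n\ge2^{Cd}|F|$, then ${\rm SPEX}(n,F^{p+1})={\rm EX}(n,F^{p+1})=\{T_r(n)\}$.
\end{cor}

{\bf Example 3.} Spectral stability.
The stability lemma on which \cite{FL} is based remains true for forbidden graphs of linear order.

\begin{cor}\label{cor:stab}
For every $r\ge2$ and $\varepsilon>0$ there are $\tau,C>0$ with the following property. Let $H$ be $d$-degenerate with $\chi(H)=r+1$, and let $G$ be an $H$-free graph of order $n\ge2^{Cd}|H|$ with $\rho(G)\ge(1-\frac1r-\tau)n$. Then $G$ differs from a copy of $T_r(n)$ in at most $\varepsilon n^2$ edges.
\end{cor}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:ramsey}}

We begin with Theorem \ref{thm:main}. Set
$$k=|H|,\qquad D=4d,\qquad \theta=\frac{\alpha^2n}{4r},$$
so that $t=4D$. The hypothesis on $n$ gives
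\begin{equation}\label{eq:theta}
2^{10}rk\le\theta\le n,\qquad \theta\ge\sqrt n,\qquad n\ge(100d)^{16}.
\end{equation}

Given a frame $T$ of width $t$ on $U_1,\dots,U_r$, define
$$A_i=U_i\cap\bigcap_{j\ne i}N(T_j)\qquad\text{and}\qquad B_i=\bigcup_{j\ne i}A_j.$$
For a tuple $Q$ of vertices of $B_i$, let $N_i(Q)=A_i\cap N(Q)$. The entries of $T_i$ lie in $A_i$ and are adjacent to every vertex of $B_i$. Hence
\begin{equation}\label{eq:key}
\text{every entry of $T_i$ belongs to $N_i(Q)$.}
\end{equation}
In particular $N_i(Q)\neq\varnothing$. The \emph{defect} of $Q$ is
$$\omega_i(Q)=\begin{cases}\theta/|N_i(Q)|&\text{if }|N_i(Q)|<\theta,\\ 0&\text{otherwise.}\end{cases}$$
A defect is either $0$ or larger than $1$.

\begin{lem}\label{lem:frame}
There is a frame $T$ for which
\begin{equation}\label{eq:S}
S(T):=\sum_{i=1}^r\sum_{\ell=0}^{D}\Big(\frac4\theta\Big)^{\ell}\sum_{Q\in B_i^\ell}\omega_i(Q)^{t}\le\frac12.
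\end{equation}
\end{lem}

\begin{proof}
Let $f$ be the number of frames on $U_1,\dots,U_r$, and let $f_i$ be the number of frames on the same sets with $U_i$ omitted. By \eqref{eq:ratio}, $f\ge(\alpha n)^tf_i$.

Fix $i$ and $\ell$. We sum $\omega_i(Q)^t$ over all pairs $(T,Q)$ with $Q\in B_i^\ell$. First choose the tuples $T_j$ with $j\ne i$, and choose $Q$; there are at most $f_in^\ell$ possibilities. These choices determine $A_i$, $N_i(Q)$ and $\omega_i(Q)$. By \eqref{eq:key}, at most $|N_i(Q)|^t$ choices of $T_i$ remain, and $|N_i(Q)|^t\omega_i(Q)^t\le\theta^t$. So the sum is at most $f_in^\ell\theta^t$. For a uniformly random frame $T$ we conclude that
$$\E S(T)\le r\sum_{\ell=0}^D\Big(\frac{4n}{\theta}\Big)^\ell\Big(\frac{\theta}{\alpha n}\Big)^{4D}
\le2r\Big(\frac{4\theta^3}{\alpha^4n^3}\Big)^D=2r\Big(\frac{\alpha^2}{16r^3}\Big)^D\le\frac12.\qedhere$$
\end{proof}

Fix such a frame from now on. By \eqref{eq:S}, each $Q\in B_i^\ell$ with $\ell\le D$ has $\omega_i(Q)^{4D}\le\theta^D$. Therefore
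\begin{equation}\label{eq:floor}
|N_i(Q)|\ge\theta^{3/4}.
\end{equation}

\begin{lem}\label{lem:blocks}
The set $V(H)$ has a partition into non-empty blocks $W_1,\dots,W_m$ such that each block is monochromatic, each vertex has at most $D$ neighbors in earlier blocks, and
$$\sigma:=\sum_{b=1}^m\sqrt{|W_b|}\le4\sqrt{rk}.$$
\end{lem}

\begin{proof}
Let $X_0=V(H)$, and let $X_{j+1}$ consist of the vertices of $X_j$ with more than $D$ neighbors in $X_j$. Since $e(H[X_j])\le d|X_j|$, we have $|X_{j+1}|\le|X_j|/2$. Split each layer $X_j\setminus X_{j+1}$ into its non-empty color classes, and list the resulting blocks by decreasing $j$. A vertex of $X_j\setminus X_{j+1}$ has all its earlier neighbors in $X_j$, so it has at most $D$ of them. By the Cauchy--Schwarz inequality, $\sigma\le\sum_{j\ge0}\sqrt{rk2^{-j}}\le4\sqrt{rk}$.
\end{proof}

Put $\pi_b=\sqrt{|W_b|}/\sigma$, so that $\sum_b\pi_b=1$. Give each vertex of $G$ a random label, independently, using label $b$ with probability $\pi_b$. Let $V_b$ be the set of vertices with label $b$. Call the labeling \emph{good} if, whenever $W_b$ has color $i$,
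$$|N_i(Q)\cap V_b|\ge\tfrac12\pi_b|N_i(Q)|\qquad\text{for all }Q\in B_i^\ell\text{ and }0\le\ell\le D.$$

\begin{lem}\label{lem:good}
The labeling is good with probability at least $3/4$.
\end{lem}

\begin{proof}
By \eqref{eq:theta}, $\pi_b\ge1/(4\sqrt{rk})\ge8/\sqrt\theta$. By Chernoff's inequality and \eqref{eq:floor}, a given pair $(b,Q)$ fails with probability at most
$$\exp(-\pi_b|N_i(Q)|/8)\le\exp(-\theta^{1/4})\le\exp(-n^{1/8}).$$
There are at most $2kn^D\le n^{D+1}$ pairs. Moreover, $n^{1/8}\ge100d\,n^{1/16}\ge6d\ln n\ge(D+2)\ln n$. So the probability that some pair fails is at most $1/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We build an embedding $\varphi$ at random. If the labeling is not good, we stop at once. Otherwise we treat $W_1,\dots,W_m$ in turn, and map a block $W_b$ of color $i$ into $A_i\cap V_b$.

Suppose that all blocks before $W_b$ have been embedded. For $v\in W_b$, let $Q_v$ list the images of the earlier neighbors of $v$, in an order fixed in advance. These neighbors do not have color $i$, so $Q_v\in B_i^\ell$ for some $\ell\le D$. Set
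$$\omega_v=\omega_i(Q_v),\qquad y_v=\max\{1,\omega_v\},\qquad C_v=N_i(Q_v)\cap V_b.$$
Since $|N_i(Q_v)|\ge\theta/y_v$ and the labeling is good, $|C_v|\ge\pi_b\theta/(2y_v)$. We stop if
\begin{equation}\label{eq:stop}
\sum_{v\in W_b}y_v>\frac{\pi_b\theta}{4}.
\end{equation}
Otherwise we go through $W_b$ in non-increasing order of $y_v$, and choose $\varphi(v)$ uniformly among the unused vertices of $C_v$. If $v$ is the $j$-th vertex in this order, then $jy_v\le\pi_b\theta/4$, and so $|C_v|\ge2j$. Only $j-1$ vertices of $V_b$ have been used. Hence
\begin{equation}\label{eq:choices}
\text{there are at least }\frac{|C_v|}{2}\ge\frac{\pi_b\theta}{4y_v}\text{ choices for }\varphi(v).
\end{equation}
If the process stops before reaching the block of $v$, we set $\omega_v=0$ and $y_v=1$.

Every block is an independent set. So if the process never stops, $\varphi$ is an embedding of the required kind. We show that this happens with positive probability. All expectations below are taken over both the labeling and the process, unless stated otherwise.

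\begin{claim}\label{claim:dom}
Let $u_1,\dots,u_\ell$ be distinct vertices of $H$, and let $x_1,\dots,x_\ell\in V(G)$. Let $I$ be the indicator of the event that $u_a$ is embedded at $x_a$ for every $a$. Then
$$\E\Big[\frac{I}{y_{u_1}\cdots y_{u_\ell}}\Big]\le\Big(\frac4\theta\Big)^\ell.$$
\end{claim}

\begin{proof}
We may assume that the $x_a$ are distinct, since otherwise $I=0$. Let $u_a\in W_{b_a}$, and condition on the labeling. Run a process $M$ that starts at $1$ and, at the moment when $u_a$ is embedded, is multiplied by
$$\mathbf 1\{\varphi(u_a)=x_a\}\cdot\frac{\pi_{b_a}\theta}{4y_{u_a}}.$$
The value $y_{u_a}$ is known before this moment. By \eqref{eq:choices}, the factor has conditional expectation at most $1$, so $M$ is a non-negative supermartingale. When $I=1$, its final value is $\prod_a\pi_{b_a}\theta/(4y_{u_a})$. Hence, given the labeling, the expectation in the claim is at most $\prod_a4/(\pi_{b_a}\theta)$. It is zero unless $x_a\in V_{b_a}$ for all $a$, and this event has probability $\prod_a\pi_{b_a}$.
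\end{proof}

\begin{claim}\label{claim:moment}
For every $v\in V(H)$ we have $\E\omega_v^D\le1$, and hence $\E y_v\le\E y_v^D\le2$.
\end{claim}

\begin{proof}
We use induction along the blocks. Let $v$ have color $i$ and earlier neighbors $u_1,\dots,u_\ell$, and put $Y=y_{u_1}\cdots y_{u_\ell}$. If $\ell=0$, then $Y=1$. Otherwise $Y\le\frac1\ell\sum_ay_{u_a}^\ell\le\frac1\ell\sum_ay_{u_a}^D$. In both cases $\E Y\le2$, by the induction hypothesis. Summing over the possible values of $Q_v$, and using Claim \ref{claim:dom} and \eqref{eq:S}, we get
$$\E\Big[\frac{\omega_v^{2D}}{Y}\Big]\le\Big(\frac4\theta\Big)^\ell\sum_{Q\in B_i^\ell}\omega_i(Q)^{2D}\le S(T)\le\frac12.$$
The claim now follows from the inequality $\omega_v^D\le Y/4+\omega_v^{2D}/Y$.
\end{proof}

By Claim \ref{claim:moment} and Markov's inequality, \eqref{eq:stop} holds with probability at most $8|W_b|/(\pi_b\theta)$. By Lemmas \ref{lem:blocks} and \ref{lem:good} and by \eqref{eq:theta}, the process stops with probability at most
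$$\frac14+\sum_{b=1}^m\frac{8|W_b|}{\pi_b\theta}=\frac14+\frac{8\sigma^2}{\theta}\le\frac14+\frac{128rk}{\theta}\le\frac38.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ramsey}]
Put $t=16d$, $s=2rt$ and $N=q^{qs}$, and note that $n\ge N$. By the Erd\H{o}s--Szekeres bound, every set of $N$ vertices contains a monochromatic $K_s$. By double counting there are at least $\binom ns/\binom Ns\ge(n/N)^s$ monochromatic copies of $K_s$. So the graph $G$ formed by one of the colors contains at least $(n/N)^s/q$ of them, and
$$z_{2r,t}(G)\ge N^{-2rt}/q.$$
Since $z_{r,t}(G)\le1$, there is $j\in\{r+1,\dots,2r\}$ with
$$\frac{z_{j,t}(G)}{z_{j-1,t}(G)}\ge\big(N^{-2rt}/q\big)^{1/r}\ge N^{-3t}.$$
Apply Theorem \ref{thm:main} with $j$ in place of $r$, with all $U_i$ equal to $V(G)$, and with $\alpha=N^{-3}=q^{-96qrd}$. Its hypothesis on $n$ holds because
$$(100d)^{16}(2r)^2\alpha^{-4}\le q^{28qrd}\cdot q^{qrd}\cdot q^{384qrd}\le q^{500qrd}.$$
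Every $r$-colorable graph is $j$-colorable, so $G$ contains all the required graphs. For the last assertion, take $q=2$ and use $\chi(H)\le d+1$.
\end{proof}

\section{Proofs of Theorems \ref{thm:exact} and \ref{thm:ess}}

Fix $r\ge2$ and set
$$\gamma=1-\frac1r,\qquad \eta=\frac1{400r^2},\qquad \xi=\frac{\eta^2}{20},\qquad \kappa=\frac{\xi}{e^{2r}r!}.$$
Implied constants depend only on $r$, unless a subscript shows otherwise. We need three known results.

\begin{lem}[Nikiforov \cite{Nblow}]\label{lem:nik}
For every $a>0$ there is $a'=a'(a,r)>0$ such that every graph of order $N$ with at least $aN^{r+1}$ copies of $K_{r+1}$ contains $K_{r+1}(\lfloor a'\ln N\rfloor)$.
\end{lem}

\begin{lem}[Balogh et al.\ \cite{BBC}]\label{lem:far}
If a graph $G$ of order $n$ cannot be made $r$-partite by deleting fewer than $m$ edges, then it contains at least
$\frac{n^{r-1}}{e^{2r}r!}\big(e(G)+m-\frac{\gamma n^2}{2}\big)$ copies of $K_{r+1}$.
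\end{lem}

\begin{lem}[Nikiforov \cite{Nturan}]\label{lem:turan}
Every $K_{r+1}$-free graph $G$ of order $n$ satisfies $\rho(G)\le\rho(T_r(n))\le\gamma n$, and $\rho(G)=\rho(T_r(n))$ only if $G\cong T_r(n)$.
\end{lem}

We first deal with graphs that have many cliques.

\begin{lem}\label{lem:cliques}
Let $a>0$, and let $G$ be a graph of order $n$ with at least $an^{r+1}$ copies of $K_{r+1}$. Then $z_{r+1,t}(G)\ge2^{-O_{a,r}(t^2)}$ for all $t\ge1$. Consequently, there is $C=C(a,r)$ such that $G$ contains every $d$-degenerate $(r+1)$-colorable graph $H$ with $n\ge2^{Cd}|H|$.
\end{lem}

\begin{proof}
Choose vertices $v_1,\dots,v_N$ of $G$ independently and uniformly, where $N\ge2(r+1)$. Form a graph on $[N]$ by joining $i$ and $j$ when $v_iv_j\in E(G)$. Each $(r+1)$-subset of $[N]$ is a clique with probability at least $(r+1)!\,a\ge2a$. So with probability at least $a$, the new graph has at least $a\binom N{r+1}=\Omega_{a,r}(N^{r+1})$ copies of $K_{r+1}$. By Lemma \ref{lem:nik} it then contains $K_{r+1}(t)$, for a suitable $N=2^{O_{a,r}(t)}$. The union bound gives $a\le N^{(r+1)t}z_{r+1,t}(G)$, which is the first assertion. The second follows from Theorem \ref{thm:main} with $t=16d$ and $\alpha=2^{-O_{a,r}(d)}$.
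\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
By the stability theorem for $K_{r+1}$ (see \cite{Nstab,DKL}), there is $0<\tau<\min\{\varepsilon,1\}$ such that every $K_{r+1}$-free graph of large order $n$ and spectral radius at least $(\gamma-2\tau)n$ is within $\varepsilon n^2/2$ edges of $T_r(n)$. By the removal lemma, there is $a>0$ such that a graph with fewer than $an^{r+1}$ copies of $K_{r+1}$ becomes $K_{r+1}$-free after deleting at most $\tau^2n^2/2$ edges. By Lemma \ref{lem:cliques}, this applies to $G$ if $C$ is large. The deleted edges form a graph of spectral radius at most $\tau n$, so the deletion lowers $\rho(G)$ by at most $\tau n$. The result follows.
\end{proof}

The next lemma describes graphs with large minimum degree and few cliques. Given a vertex partition, an edge is \emph{inner} if both its ends lie in the same part.

\begin{lem}\label{lem:structure}
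Let $G$ have order $n$, minimum degree at least $(\gamma-\xi)n$, and fewer than $\kappa n^{r+1}$ copies of $K_{r+1}$. Then there are a partition $V(G)=V_1\cup\dots\cup V_r$ and sets $U_i\subseteq V_i$ with $|U_i|\ge n/(2r)$ such that, for all $i\ne j$:\\
(i) every vertex of $V_i$ has at least $|U_j|/3$ neighbors in $U_j$;\\
(ii) every vertex of $U_i$ has at most $|U_j|/(100r)$ non-neighbors in $U_j$;\\
(iii) at least half of the inner edges have an end in $U_1\cup\dots\cup U_r$.
\end{lem}

\begin{proof}
Choose a partition that minimizes the number $m$ of inner edges. Since $e(G)\ge(\gamma-\xi)n^2/2$, Lemma \ref{lem:far} gives $m<\frac32\xi n^2$. Thus
$$\frac{\gamma n^2}2-2\xi n^2<e(G)-m\le\sum_{i<j}|V_i||V_j|=\frac{\gamma n^2}2-\frac12\sum_i\Big(|V_i|-\frac nr\Big)^2,$$
and so $\big||V_i|-n/r\big|\le\eta n/2$ for all $i$. For $v\in V_i$, let $\mu(v)$ be the number of its non-neighbors outside $V_i$. The degree of $v$ is $n-|V_i|-\mu(v)+\deg(v,V_i)$. Hence
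\begin{equation}\label{eq:miss}
\mu(v)\le\deg(v,V_i)+\eta n.
\end{equation}
Let $X$ be the set of vertices with more than $\eta n$ neighbors in their own part, and let $U_i=V_i\setminus X$. Then $|X|\le2m/(\eta n)\le\eta n/2$, and $|U_i|\ge n/r-\eta n\ge n/(2r)$.

For $v\in U_i$, \eqref{eq:miss} gives $\mu(v)\le2\eta n\le|U_j|/(100r)$, which proves (ii). For $v\in V_i$, the choice of the partition gives $\deg(v,V_i)\le\deg(v,V_j)$. So \eqref{eq:miss} implies $|V_j|-\deg(v,V_j)\le\deg(v,V_j)+\eta n$. Consequently,
$$\deg(v,U_j)\ge\frac{|V_j|-\eta n}{2}-|X|\ge\frac{|U_j|}2-\eta n\ge\frac{|U_j|}{3},$$
which proves (i). Finally, every vertex of $X$ has at least as many inner edges to $V(G)\setminus X$ as to $X$. This proves (iii).
\end{proof}

To count frames in such a graph, we use a counting form of the argument of Bollob\'as and Erd\H{o}s \cite{BE}.

\begin{lem}\label{lem:extend}
Let $Y_1,\dots,Y_j,Y$ be vertex sets in a graph of order $n$, with $|Y|\ge\beta n>0$. Suppose that each vertex of $Y_i$ has at most $a_i|Y|$ non-neighbors in $Y$, where $a_1+\dots+a_j\le3/4$. Then, for all $s\ge1$,
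$$z_s(Y_1,\dots,Y_j,Y)\ge\beta^s2^{-20js^2}z_{8s}(Y_1,\dots,Y_j).$$
\end{lem}

\begin{proof}
Call a frame of width $s$ on $Y_1,\dots,Y_j$ \emph{rich} if its entries have at least $\beta n/(7\cdot2^{8js})$ common neighbors in $Y$. Take any frame $(T_1,\dots,T_j)$ of width $8s$ on these sets. For $y\in Y$, let $g(y)$ be the sum over $i$ of the proportion of entries of $T_i$ that are not adjacent to $y$. The average of $g$ is at most $3/4$, so at least $|Y|/7$ vertices $y$ have $g(y)\le7/8$. Each of them is adjacent to at least $s$ entries of every $T_i$. There are at most $2^{8js}$ ways to select $s$ positions in every $T_i$, so some selection gives a rich frame.

Each rich frame arises in this way from at most $2^{8js}n^{7js}$ frames of width $8s$. Hence there are at least $2^{-8js}z_{8s}(Y_1,\dots,Y_j)n^{js}$ rich frames. Each extends to at least $(\beta n/(7\cdot2^{8js}))^s$ frames on $Y_1,\dots,Y_j,Y$, and the bound follows.
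\end{proof}

\begin{lem}\label{lem:count}
Let $G$ have order $n$, and let $0<\varepsilon\le1/r$. If $2e(G)\ge(\gamma+\varepsilon)n^2$ or $\rho(G)\ge(\gamma+\varepsilon)n$, then $z_{r+1,t}(G)\ge\varepsilon^{O(t^2)}$ for all $t\ge1$.
\end{lem}

\begin{proof}
Suppose first that $2e(G)\ge(\gamma+\varepsilon)n^2$. Replacing all vertices by large independent sets of equal size, we may assume that $n$ is as large as we like. Choose an induced subgraph $G'$, of order $n'$ say, that maximizes $e(G')-\gamma n'^2/2$. This quantity is at least $\varepsilon n^2/2$, so $n'\ge\sqrt\varepsilon n$ and $2e(G')\ge(\gamma+\varepsilon)n'^2$. Deleting a vertex cannot increase it, so $\delta(G')\ge\gamma(n'-\frac12)\ge(\gamma-\xi)n'$. Since $z_{r+1,t}(G)\ge\varepsilon^{(r+1)t/2}z_{r+1,t}(G')$, we may assume that $G=G'$.

By Lemma \ref{lem:cliques}, and as $\varepsilon\le1/2$, we may also assume that $G$ has fewer than $\kappa n^{r+1}$ copies of $K_{r+1}$. Apply Lemma \ref{lem:structure}. There are at least $e(G)-\gamma n^2/2\ge\varepsilon n^2/2$ inner edges. By (iii), we may assume that at least $\varepsilon n^2/(4r)$ edges inside $V_1$ have an end in $U_1$. Then $z_1(V_1,U_1)\ge\varepsilon/(4r)$, and two applications of Jensen's inequality give
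$$z_s(V_1,U_1)\ge z_1(V_1,U_1)^{s^2}\ge\Big(\frac{\varepsilon}{4r}\Big)^{s^2}.$$
Take $s=8^{r-1}t$, and apply Lemma \ref{lem:extend} with $Y=U_2,\dots,U_r$ in turn. By (i) and (ii), we may take $\beta=1/(2r)$, $a_1=2/3$ for the set $V_1$, and $a_i=1/(100r)$ for the other sets. This yields
$$z_{r+1,t}(G)\ge z_t(V_1,U_1,U_2,\dots,U_r)\ge\varepsilon^{O(t^2)}.$$

Now suppose that $\rho(G)\ge(\gamma+\varepsilon)n$. Let $x$ be a non-negative eigenvector of the adjacency matrix $A$ for $\rho(G)$, scaled so that $\sum_vx_v=1$. Then
$$x^{\mathrm T}Ax=\rho(G)\sum_vx_v^2\ge\gamma+\varepsilon\qquad\text{and}\qquad x_v\le\frac1{\rho(G)}\le\frac2n.$$
Let $G_M$ arise from $G$ by replacing each vertex $v$ by an independent set of size $\lfloor Mx_v\rfloor$. As $M\to\infty$, we have $2e(G_M)/|G_M|^2\to x^{\mathrm T}Ax$ and $\limsup z_{r+1,t}(G_M)\le2^{(r+1)t}z_{r+1,t}(G)$. The first case, applied to $G_M$ with $\varepsilon/2$, completes the proof.
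\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ess}]
The first inequality follows from $\rho(G)\ge2e(G)/n$. For the second, combine Lemma \ref{lem:count} with Theorem \ref{thm:main}, taking $t=16d$ and $\alpha=\varepsilon^{O(d)}$. This gives a constant $C$ such that, for $0<\varepsilon\le1/r$, every graph of order $n\ge\varepsilon^{-Cd}|H|$ with spectral radius at least $(\gamma+\varepsilon)n$ contains $H$. Now put $c=1/C$ and $\varepsilon=(|H|/n)^{c/d}$. If $\varepsilon\le1/r$, we are done. If $\varepsilon>1/r$, the claimed bound exceeds $n$ and is trivial.
\end{proof}

We turn to color-critical graphs, starting with a minimum degree version of Theorem \ref{thm:exact}.

\begin{lem}\label{lem:mindeg}
There is a constant $C_1$ with the following property. Let $H$ be a $d$-degenerate color-critical graph with $\chi(H)=r+1$. Then every $H$-free graph $G$ of order $n\ge2^{C_1d}|H|$ with $\delta(G)\ge(\gamma-\xi)n$ is $r$-partite.
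\end{lem}

\begin{proof}
By Lemma \ref{lem:cliques}, $G$ has fewer than $\kappa n^{r+1}$ copies of $K_{r+1}$, so Lemma \ref{lem:structure} applies. Suppose that $G$ is not $r$-partite. Then there is an inner edge. By (iii), we may assume that $xy\in E(G)$ with $x\in V_1$ and $y\in U_1$. Put
$$Y_1=U_1\setminus\{x,y\}\qquad\text{and}\qquad Y_j=U_j\cap N(x)\cap N(y)\quad(2\le j\le r).$$
By (i) and (ii), $|Y_j|\ge|U_j|/4\ge n/(8r)$ for all $j\in[r]$. By (ii), each vertex of $Y_i$ has at most $|Y_j|/(25r)$ non-neighbors in $Y_j$ when $j\ne i$. We have $z_s(Y_1)\ge(8r)^{-s}$ for every $s$, so $r-1$ applications of Lemma \ref{lem:extend} give
$$z_t(Y_1,\dots,Y_r)\ge2^{-O(t^2)}.$$

Choose an edge $uv$ of $H$ and a proper $r$-coloring of $H-uv$. Since $\chi(H)=r+1$, the vertices $u$ and $v$ have the same color, say color $1$. Apply Theorem \ref{thm:main} with $t=16d$ and $\alpha=2^{-O(d)}$. If $C_1$ is large, it embeds $H-\{u,v\}$ with color $j$ inside $Y_j$ for each $j$. All neighbors of $u$ and $v$ in $H-\{u,v\}$ are mapped into $Y_2\cup\dots\cup Y_r$. So mapping $u$ to $x$ and $v$ to $y$ completes a copy of $H$, a contradiction.
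\end{proof}

To pass from the spectral radius to the minimum degree, we delete vertices with small eigenvector entries, as Nikiforov did in \cite{Nodd}. Write $h(G)=\rho(G)-\gamma|G|$.

\begin{lem}\label{lem:delete}
Let $G$ have order $m\ge3/\xi$. If $-1\le h(G)\le\xi m/20$ and $\delta(G)<(\gamma-\xi)m$, then $h(G-v)\ge h(G)+\xi/3$ for some vertex $v$.
\end{lem}

\begin{proof}
Write $\rho=\rho(G)$ and $\delta=\delta(G)$. Let $x$ be a non-negative unit eigenvector for $\rho$, and let $x_v$ be its smallest entry. The eigenvalue equation at a vertex of minimum degree and the Cauchy--Schwarz inequality give
$$\rho^2x_v^2\le\delta\big(1-(m-\delta)x_v^2\big).$$
If $x_v>0$, then $\delta>0$ and
$$\frac1{x_v^2}\ge\frac{\rho^2}{\delta}+m-\delta\ge m+2(\rho-\delta)\ge m+2\xi m-2\ge(1+\xi)m+1.$$
So in all cases $x_v^2/(1-x_v^2)\le1/((1+\xi)m)$. Restricting $x$ to $G-v$, we obtain
$$\rho(G-v)\ge\frac{\rho-2\rho x_v^2}{1-x_v^2}=\rho-\frac{\rho x_v^2}{1-x_v^2}\ge\rho-\frac{\gamma+\xi/20}{1+\xi}.$$
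Hence $h(G-v)-h(G)\ge\xi(\gamma-\frac1{20})/(1+\xi)\ge\xi/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Choose $C$ large in terms of $r$ and $C_1$. The graph $T_r(n)$ is $H$-free, and $2e(T_r(n))/n\ge\gamma n-r/(4n)$. So every $G\in{\rm EX}(n,H)\cup{\rm SPEX}(n,H)$ satisfies $h(G)\ge-\xi/4$. By Tur\'an's theorem and Lemma \ref{lem:turan}, it suffices to show that such a graph $G$ is $r$-partite.

By Theorem \ref{thm:ess} and the choice of $C$, every subgraph $G'$ of $G$ of order $m\ge n/2$ satisfies
\begin{equation}\label{eq:upper}
h(G')\le m\Big(\frac{2|H|}{n}\Big)^{c/d}\le\frac{\xi m}{20}.
\end{equation}
Start from $G$. While the current graph has order $m\ge n/2+1$ and minimum degree less than $(\gamma-\xi)m$, delete a vertex given by Lemma \ref{lem:delete}. Each deletion raises $h$ by at least $\xi/3$. Let $G'$ be the final graph and let $m\ge n/2$ be its order.

If $m<n/2+1$, then $h(G')\ge(n/2-1)\xi/3-\xi/4>\xi m/20$, contrary to \eqref{eq:upper}. Hence $\delta(G')\ge(\gamma-\xi)m$, and $G'$ is $r$-partite by Lemma \ref{lem:mindeg}. Lemma \ref{lem:turan} now gives $h(G')\le0$. A single deletion would already have made $h$ at least $\xi/3-\xi/4>0$. So no vertex was deleted, and $G=G'$ is $r$-partite.
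\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Put $\pi=1-1/(2r)\le e^{-1/(2r)}$, and let $n\ge4r$. By Markov's inequality, with probability at least $1/3$ the random graph $G(n,\pi)$ has fewer than $3n^2/(8r)\le n^2/(2r)-n/2$ non-edges. It then has more than $\gamma n^2/2$ edges, so its size and its spectral radius both exceed those of $T_r(n)$. Hence $n_0(H)>n$ whenever $G(n,\pi)$ contains $H$ with probability less than $1/3$.

(i) The graph $K_{|H|-1}$ is $H$-free and not $r$-partite, so $n_0(H)\ge|H|$. Next, $H$ has a subgraph of minimum degree $d$, on $\ell\ge3$ vertices say. For $n=\lfloor\frac12e^{d/(4r)}\rfloor\ge4r$, the expected number of its copies in $G(n,\pi)$ is at most $(n\pi^{d/2})^\ell\le1/8$.

(ii) Let $H$ be the disjoint union of $K_{d,k}$ and $K_{r+1}$, where $k$ is large, and let $n=\lfloor\frac12\pi^{-d}k\rfloor$. In $G(n,\pi)$, any $d$ given vertices have at most $k/2$ common neighbors in expectation. By Chernoff's inequality, $G(n,\pi)$ contains $K_{d,k}$ with probability at most $n^de^{-k/6}=o(1)$. So $n_0(H)>\frac12\pi^{-d}k\ge\frac14e^{d/(2r)}|H|$.

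(iii) Let $d=ra$, fix a small $\varepsilon>0$, let $n$ be large, and put $k=\lceil2\varepsilon^an\rceil$. Start with $K_{r+1}(a)$, with classes $Z_1,\dots,Z_{r+1}$. For each $i$, add $k$ new vertices joined to $\bigcup_{j\ne i}Z_j$. The resulting graph $H$ is $d$-degenerate, with $\chi(H)=r+1$ and $|H|\le3(r+1)\varepsilon^an$.

Split one class $V_1$ of $T_r(n)$ into two halves, and join each pair across the halves independently with probability $\varepsilon$. With high probability, the resulting graph $G$ has at least $\gamma n^2/2+\varepsilon n^2/(5r^2)$ edges, and $G[V_1]$ contains no $K_{a,k}$. Suppose that $H\subseteq G$. At most two of the sets $Z_i$ meet $V_1$, since $G[V_1]$ is bipartite, and every other class of $T_r(n)$ meets at most one of them. So we may assume that $Z_1\cup Z_2\subseteq V_1$ and that $Z_3,\dots,Z_{r+1}$ occupy the other $r-1$ classes. The $k$ new vertices joined to $Z_2\cup\dots\cup Z_{r+1}$ then lie in $V_1$ and form a $K_{a,k}$ with $Z_2$, a contradiction.

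Thus a bound with exponent $\lambda$ in place of $c/d$ implies $2\varepsilon/(5r^2)\le(3(r+1)\varepsilon^a)^\lambda$. Letting $\varepsilon\to0$ gives $\lambda\le1/a=r/d$.
\end{proof}

\begin{remark}
Three problems are left open. First, Theorem \ref{thm:ramsey} gives $2^{O(d^2)}$, while the conjectured constant is $2^{O(d)}$. The extra factor in the exponent arises because each $A_i$ is the common neighborhood of about $rt$ vertices. Second, Corollary \ref{cor:threshold} characterizes polynomial thresholds, but it does not decide Question \ref{ques} for families whose degeneracy is unbounded and at most logarithmic. Third, for edge blow-ups that are not color-critical, we have obtained only asymptotic and stability results in the linear range. It would be interesting to find the least $n$ for which the exact formulas of \cite{Yuan,FL} hold.
\end{remark}

\end{document}
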